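\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\swapnumbers
\newtheorem{piece}[theorem]{}

\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Existence of taut foliations on 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57R30; 57K40, 53C12}
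\keywords{Taut foliation, four-manifold, $h$--principle, minimal genus}

\begin{abstract}
We prove that every oriented $2$--plane field on a closed oriented $4$--manifold is homotopic to a taut foliation. The foliation can be chosen to have all leaves dense, to be transverse to a null-homotopic torus, and to be calibrated by an exact form. The same holds in the presence of the singularities of Lefschetz pencils. If one self-similar singular point is allowed, no inequality on the Euler classes is needed.

It follows that the genus bound conjectured by Kronheimer for taut foliations fails, even for non-singular foliations of the $K3$ surface.
\end{abstract}

\maketitle

\section{Introduction}

On a $3$--manifold, foliations exist in every homotopy class, but taut ones are rigid enough to bound the genus of embedded surfaces \cite{T-norm}. On a $4$--manifold, foliations by surfaces are again plentiful \cite{T-codim2,S}. The general constructions produce Reeb components, however, and this left room for the hope that taut foliations would be rigid here too \cite{K,S}. We show that they exist in every homotopy class.

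\subsection{Summary}

(Everything is smooth and oriented, and foliations and plane fields are $2$--dimensional. We write $M$ for a closed connected $4$--manifold, and $W$ for a connected $4$--manifold without boundary that need not be compact.)

Our starting point is the following result \cite[Theorem 2.1]{S}.

\begin{theorem}[A.~Scorpan 2003]\label{thm-scorpan}
Suppose that $\tau+\nu\in H^2(M;\Z)$ is the first Chern class of an almost-complex structure, and that $n=\chi(M)-\tau\nu\geq0$. Then $\tau$ and $\nu$ are the tangent and normal Euler classes of a foliation with $n$ singular points, each modeled at will on the levels of $z_1/z_2$ or of $z_1z_2$.
\end{theorem}

We improve it in two ways. Under the same hypotheses, and with the same singularities, the foliation can be made \emph{taut} (Theorem \ref{thm-exist}). With a different singularity, both hypotheses can be reduced to the unavoidable congruence $\tau+\nu\equiv w_2(M)$, and the foliation is still taut (Theorem \ref{thm-free}). Closed leaves and transversals can be prescribed as well (Theorem \ref{thm-leaf}). All of this comes from a relative $h$--principle for taut foliations, whose hypothesis is both necessary and sufficient (Theorem \ref{thm-main}).

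The proof has three stages. We first make all leaves dense, at the cost of finitely many holes where the plane field is not integrable. We then pass an embedded transverse torus through each hole; this is the main step. Finally, knot surgery along these tori gives the leaves enough genus to fill the holes, while changing neither the manifold nor the homotopy class of the plane field.

The results are stated in Section \ref{sec-statements}, compared with earlier work in Section \ref{sec-context}, and proved in Section \ref{sec-proofs}. One analytic lemma is postponed to Section \ref{sec-appendix}.

\subsection{Why care?}

A main motivation for studying foliations on $4$--manifolds has been Kronheimer's Conjecture \ref{conj}, that taut foliations satisfy an adjunction inequality. Our results show that tautness puts no restriction at all on the homotopy class of a foliation, and the conjecture fails (Corollary \ref{cor-k3}). They also give foliations with dense leaves and no transverse invariant measure on manifolds such as $S^2\times S^2$, $S^1\times S^3$ and $K3$.

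\section{Statements}\label{sec-statements}

(Surfaces, their homology classes and their Poincar\'e duals are denoted by the same letters. Homotopies of foliations are always homotopies of plane fields.)

A foliation is \emph{taut} if its leaves are minimal surfaces for some metric. It is \emph{calibrated} if some closed $2$--form is positive on its leaves. We will call it \emph{completely taut} if all its leaves are dense and it is transverse to some embedded null-homotopic torus. Each of these properties implies the one before, see Proposition \ref{prop-calibrate}. For a singular foliation, they refer to the complement of the singular points.

\subsection{Main existence results}

\begin{theorem}[Taut $h$--principle]\label{thm-main}
Let $\F_0$ be a foliation of $W$, and assume that some compact set meets all its leaves. Then $\F_0$ is homotopic, by a compactly supported homotopy, to a completely taut foliation.
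\end{theorem}

The assumption is necessary, since the support of the homotopy together with the transverse torus must meet every leaf of $\F_0$. Combined with Thurston's Theorem \ref{thm-thurston}, this gives:

\begin{corollary}\label{cor-closed}
Every plane field on $M$ is homotopic to a completely taut foliation.
\end{corollary}

Call a singular point \emph{holomorphic} if, in some complex coordinates, the foliation is generated by a holomorphic vector field with an isolated zero. Following \cite{S}, it is of \emph{positive} or \emph{negative type} according to whether the coordinates preserve or reverse the orientation. Its \emph{Hopf degree} is the index of the vector field. The levels of $z_1/z_2$ and of $z_1z_2$ have degree $1$.

For classes $\tau,\nu\in H^2(M;\Z)$ such that $c=\tau+\nu$ reduces to $w_2(M)$, set
\[
m=\tfrac14\bigl(p_1(M)+2\chi(M)-c^2\bigr),\qquad n=\chi(M)-\tau\nu-m .
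\]
The class $c$ comes from an almost-complex structure exactly when $m=0$.

\begin{theorem}[Taut Existence Theorem]\label{thm-exist}
Assume $m,n\geq0$. Choose holomorphic singularities of positive type with total degree $n$, and of negative type with total degree $m$. Then $M$ has a completely taut foliation $\F$ with exactly these singularities, and with $e(T\F)=\tau$ and $e(N\F)=\nu$.
\end{theorem}

The tautness extends across the singular points:

\begin{proposition}\label{prop-calibrate}
Let $\F$ be a completely taut foliation of $M$ with finitely many singular points. Then $\F$ has no non-zero transverse invariant measure, and some exact $2$--form $\omega$ on $M$ is positive on its leaves.

If all the singularities are holomorphic, then $\omega$ can be taken to be the standard K\"ahler form near them, and it calibrates the leaves for a smooth metric on all of $M$. In particular, compact pieces of leaves minimize area in their homology classes.
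\end{proposition}

\subsection{Removing the restrictions}

Holomorphic singularities have positive degree, which forces $m,n\geq0$. How to fill in a singularity of negative degree was left open in \cite[\S4.6]{S}. Call a singular point \emph{self-similar} if, in some coordinates centered there, the foliation is invariant under $x\mapsto x/2$.

\begin{theorem}[No inequalities]\label{thm-free}
For any $\tau,\nu\in H^2(M;\Z)$ with $\tau+\nu\equiv w_2(M)\pmod 2$, there is a completely taut foliation $\F$ with a single, self-similar, singular point, and with $e(T\F)=\tau$ and $e(N\F)=\nu$.
\end{theorem}

Thus every $M$ has such a foliation. This includes $\#^kS^1\times S^3$ for $k>1$, where holomorphic singularities are not enough \cite[\S4.7]{S}.

\subsection{Prescribing leaves and closed transversals}

\begin{theorem}\label{thm-leaf}
Let $\xi$ be a plane field on $M$ with Euler classes $\tau=e(\xi)$ and $\nu=e(TM/\xi)$. Let $S\subset M$ be a closed connected surface of genus $g$.
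\begin{enumerate}
\item If $\nu\cdot S=\chi(S)$ and $\tau\cdot S=S\cdot S$, then $\xi$ is homotopic to a completely taut foliation transverse to $S$.
\item For $g\geq1$, the field $\xi$ is homotopic to a calibrated foliation with $S$ as a leaf if and only if
\[
\tau\cdot S=\chi(S),\quad \nu\cdot S=S\cdot S,\quad |S\cdot S|\leq g-1,\quad S\neq0\text{ in }H_2(M;\R).
\]
\end{enumerate}
\end{theorem}

\section{Context}\label{sec-context}

\subsection{Taut foliations}

Sullivan characterized tautness in terms of invariant measures \cite{Su1,Su2}, and calibrated foliations were studied by Harvey and Lawson \cite{HL}. A Reeb component is incompatible with tautness, and the holes in Thurston's construction \cite{T-codim2} are filled with Reeb components. This limitation is inherited by the foliations of \cite{S}, by the foliations with prescribed leaves of Mitsumatsu--Vogt \cite{MV1} and Bowden \cite{B}, and by Meigniez's refinement of Thurston's theorem \cite{M2}. In particular, the first three conditions in Theorem \ref{thm-leaf}(2) are those found in \cite{MV1} for foliations that need not be taut.

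A foliation is calibrated if each leaf meets a closed transversal. In codimension $2$ this criterion was thought to apply only rarely \cite{S-survey}. By Corollary \ref{cor-closed}, it applies in every homotopy class.

The closest earlier result is in codimension one. Meigniez \cite{M1} proved that, in dimensions at least $4$, every hyperplane field on a closed manifold is homotopic to a foliation with dense leaves. His leaves have dimension at least $3$, and the statement fails on $3$--manifolds. We borrow his overall plan: create density first, then fill the holes without creating interior leaves.

Several other ideas are borrowed too. Enlarging a hole along a closed transversal, and filling it by means of commutators, go back to Thurston \cite{T-codim1}. The tangencies that we remove from our tori are the wrinkles of Eliashberg and Mishachev \cite{EM}. We remove them using one disk installed in advance, much as an overtwisted disk is used in \cite{E}.

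\subsection{Minimal genus of embedded surfaces}

Kronheimer \cite{K} proved that a taut foliation of an irreducible $3$--manifold gives genus bounds in its product with a circle. We quote the proposed generalization in the form recorded in \cite[Conjecture 3.9]{S}. Here $c_1(J_\F)=e(T\F)+e(N\F)$.

\begin{conjecture}[P.~Kronheimer 1999]\label{conj}
If $\F$ is a taut foliation of $M$, then every embedded surface $S$ without sphere components satisfies
$\chi(S)+S\cdot S\leq c_1(J_\F)\cdot S$.
\end{conjecture}

It was understood that some manifolds, such as products with $S^2$, would have to be excluded. The following counterexample is simply connected and symplectic, and has $b_2^+=3$.

\begin{corollary}\label{cor-k3}
The $K3$ surface contains a torus $S$ with $S\cdot S=0$ such that, for every $k\in\Z$, some non-singular completely taut foliation $\F$ has $c_1(J_\F)\cdot S=2k$. Hence Conjecture \ref{conj} is false.
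\end{corollary}

\begin{proof}
Let $f$ be a fiber of an elliptic fibration with a section. Smoothing the union of $f$ and the section gives a torus $S$ with $S\cdot S=0$ and $f\cdot S=1$. The orthogonal complement of $f$ and $S$ contains a hyperbolic summand, and hence a class $d$ with $d^2=-24$. Take $\tau=kf+d$ and $\nu=kf-d$. Then $c=2kf$ is even, $c^2=0$ and $\tau\nu=24$. Since $\chi=24$ and $p_1=-48$, we get $m=n=0$. Apply Theorem \ref{thm-exist}.
\end{proof}

\begin{example}
\emph{Closed leaves need not minimize genus.} In $T^2\times T^2$, let $S$ be $T^2\times\{pt\}$ with $g-1$ trivial handles added. The classes $\tau=(2-2g)[\{pt\}\times T^2]$ and $\nu=0$ have $m=n=0$, so they belong to a plane field. By Theorem \ref{thm-leaf}, $S$ is a leaf of a calibrated foliation, although it is homologous to a torus.
\end{example}

\begin{remark}
In \cite{S} it is suggested that one might add to Conjecture \ref{conj} the hypothesis that $\F$ has a transverse foliation. We prove nothing about that variant.
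\end{remark}

\section{Proofs}\label{sec-proofs}

A \emph{box} is an embedded product $E\times\Delta$ of two closed $2$--disks, possibly with corners. The plane field tangent to the disks $E\times\{y\}$ is \emph{horizontal}. A \emph{flow box} is a box in which the foliation is horizontal. We will often use this fact:
\begin{itemize}
\item[$(*)$] A connected surface remains connected after removing a locally finite family of disjoint closed disks, arcs and points.
\end{itemize}

\subsection{Thurston's theorems}

\begin{theorem}[W.~Thurston 1974]\label{thm-thurston}
A plane field on a $4$--manifold that is integrable near a closed set is homotopic, relative to a neighborhood of that set, to a foliation.
\end{theorem}

See \cite{T-codim2}, or \cite[Theorem 1.1]{MV2} for this formulation. We also need two facts about the group $\Diff_c(\R^2)$ of compactly supported diffeomorphisms. It is contractible \cite{Sm}, and each of its elements is a product of commutators \cite{T-diff,Ep}.

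\begin{piece}\label{pc-graph}
\emph{In proving Theorem \ref{thm-main}, we may assume that $W$ has the homotopy type of a graph.}

Let $X$ be the $2$--skeleton of a triangulation of $W$. Generic maps between surfaces are locally finite-to-one, so after a generic isotopy $X$ meets each leaf in a closed discrete subset of that leaf. The complement $W\setminus X$ deformation retracts to the dual graph. By $(*)$, its leaves are the sets $L\setminus X$, for $L$ a leaf of $\F_0$.

The saturations of the interiors of the flow boxes in $W\setminus X$ form an open cover of $W$. Finitely many of them cover the given compact set, and the corresponding boxes meet every leaf. So $W\setminus X$ satisfies the hypothesis of the theorem. A solution on $W\setminus X$ extends by $\F_0$ to a solution on $W$.
\end{piece}

We keep this assumption through Section \ref{sec-tori}. In particular $H^2_c(W)\cong H_2(W)=0$, and oriented vector bundles over $W$ are trivial.

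\subsection{Surgery modifications}

Let $T\subset W$ be an embedded torus. Its normal bundle is trivial. A \emph{cap} for $T$ is an embedded disk $D$ such that $C=\del D=D\cap T$ does not separate $T$, and such that $D$ and a neighborhood of $C$ in $T$ sit in some embedded $\R^3$ as $D^2\times\{0\}$ and $S^1\times[-1,1]$.

A neighborhood of $T\cup D$ then looks like a neighborhood in $\R^3\times\R$ of a standard torus in $\R^3$ with a meridian disk. Small translations along the last factor give \emph{parallel copies} of $T\cup D$. Write $T=C\times S^1$. A regular neighborhood of $T\cup D$ is
\[
N=(D^2\times C\times S^1)\cup h,
\]
where $h$ is a $2$--handle attached along $\{pt\}\times C\times\{pt\}$ with the product framing.

Let $X_K$ be the exterior of a knot $K\subset S^3$. Identify its boundary with $\del D^2\times C$ so that $\del D^2$ is the Seifert longitude and $C$ is the meridian. \emph{Knot surgery} \cite{FS} replaces $D^2\times C\times S^1$ by $X_K\times S^1$, and so it replaces $N$ by $N_K=(X_K\times S^1)\cup h$. The next lemma is due to Akbulut \cite{A}. We include a short proof, since we need control on the boundary.

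\begin{lemma}[S.~Akbulut 2002]\label{lemma-akbulut}
The identification $\del N_K=\del N$ extends to a diffeomorphism $N_K\cong N$.
\end{lemma}

\begin{proof}
Write $S^3=X_K\cup(\del D^2\times B^2)$, with $\del B^2=C$. Then $S^3\times S^1$ is the union of $X_K\times S^1$ and $(\del D^2\times S^1)\times B^2$. The handle $h$ is the product of $B^2$ with a small disk in the torus $\del D^2\times S^1$. Thus $N_K$ is the exterior of an embedding of $P\times B^2$ in $S^3\times S^1$, where $P$ is a punctured torus. The unknot gives $N$. It suffices to show that the isotopy class of this embedding does not depend on $K$.

Now $P\times B^2$ consists of a $0$--handle and two $1$--handles, running along $\{pt\}\times S^1$ and $K\times\{pt\}$. Only the last handle depends on $K$. In dimension $4$ a crossing change of $K$ is realized by an isotopy, so its core can be unknotted. Each crossing change alters the framing by $\pm2$ relative to the Seifert framing, and this is trivial in $\pi_1SO(3)$.
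\end{proof}

Suppose now that $T$ is transverse to a plane field $\xi$ that is integrable near $T$. By uniqueness of tubular neighborhoods, we may take the disks $D^2\times\{pt\}$ to lie in leaves. Let $K$ be the trefoil. Then $X_K\times S^1$ fibers over $C\times S^1$ with punctured tori as fibers, and these fibers extend $\xi$ over the surgered manifold. We call this a \emph{trefoil surgery}. It adds a handle to each leaf at each of its intersections with $T$. Fixing a diffeomorphism as in Lemma \ref{lemma-akbulut}, we view the result as a plane field on $W$, equal to $\xi$ outside $N$.

\begin{lemma}\label{lemma-even}
Take finitely many null-homotopic tori as above, pairwise disjoint together with their caps. Perform trefoil surgery on an even number of parallel copies of each. Then the new plane field is homotopic to $\xi$, with compact support.
\end{lemma}

\begin{proof}
Frame $TW$ so that the first two vectors span $\xi$. Plane fields become maps to the Grassmannian $S^2\times S^2$, and $\xi$ becomes constant. Let $f\colon W\to S^2$ be either component of the new field. It takes the base value outside the neighborhoods $N$ of the surgered copies.

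Since $H^2_c(W)=0$, the map $f$ lifts through the Hopf fibration to a map $\tilde f\colon W\to S^3$ that is constant outside a compact set. The preimage of a generic point under $\tilde f$ is a framed link inside the sets $N$. Its components are null-homotopic in $W$, so the link lies in a $4$--ball. By Pontryagin's construction, $\tilde f$, and hence $f$, is homotopic with compact support to a map supported in that ball. We must show that the resulting element of $\pi_4(S^2)$ vanishes.

A regular preimage of a compactly supported map $W\to S^2$ is a closed surface, stably framed by means of the framing of $TW$. Its class in $\Omega_2^{\rm fr}=\Z/2$ is a homotopy invariant and is additive over disjoint supports. For maps supported in a ball, it is the stabilization isomorphism $\pi_4(S^2)\cong\Z/2$. Sliding one parallel copy to another gives a homotopy between the results of the two individual surgeries, so they contribute equally. The total is therefore zero.
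\end{proof}

\subsection{Making and filling holes}

A \emph{hole} of a plane field $\xi$ is a box $H=E\times\Delta$ such that $\xi$ is transverse to all the disks $\{x\}\times\Delta$, horizontal near $E\times\del\Delta$, and integrable near $\del E\times\Delta$. Thus $\xi|_H$ is a connection with group $\Diff_c(\Int\Delta)$ that is flat near $\del E$.

A torus $T$ \emph{threads} $H$ if it is transverse to $\xi$ and meets $H$ in a single disk $\{x\}\times\Delta$, with $x\in\Int E$ and with $\xi$ horizontal near that disk.

\begin{piece}\label{pc-twist}
\emph{Twisting.} Take a flow box $[-3,3]\times[0,1]\times\Delta$ with leaf coordinates $(x_1,x_2)$, and let $\phi\in\Diff_c(\Int\Delta)$. Write $\phi$ as the time-one map of a compactly supported time-dependent vector field $Y_{x_2}$ that vanishes for $x_2$ near $0$ and $1$. Let $\beta$ be supported in $[-2,2]$ and equal to $1$ near $[-1,1]$. Deform the horizontal field linearly to
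\[
\bigl\langle\,\del_{x_1},\ \del_{x_2}+\beta(x_1)Y_{x_2}\,\bigr\rangle .
\]
The result is integrable outside the two holes $\{1\leq\pm x_1\leq3\}$, and is still horizontal where $|x_1|>2$. Crossing the box through the \emph{middle lane} $|x_1|<1$ now has holonomy $\phi$. We call this a \emph{twist by $\phi$}.
\end{piece}

\begin{proposition}[Filling the holes]\label{prop-fill}
Let $\xi$ be integrable outside finitely many disjoint holes $H_\alpha$. Suppose that each $H_\alpha$ is threaded by a null-homotopic torus $T_\alpha$ that misses the other holes and has a cap $D_\alpha$, and that the sets $T_\alpha\cup D_\alpha$ are pairwise disjoint.

Then $\xi$ is homotopic with compact support to a foliation $\F$ that agrees with $\xi$ outside an arbitrarily small neighborhood of $\bigcup(H_\alpha\cup T_\alpha\cup D_\alpha)$. If all leaves in $W\setminus\bigcup H_\alpha$ are dense there, then all leaves of $\F$ are dense in $W$.
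\end{proposition}

\begin{proof}
Consider one hole $E\times\Delta$. Its holonomy around $\del E$ is a product of $k$ commutators in $\Diff_c(\Int\Delta)$, and we may take $k$ even. Perform trefoil surgery on $k$ parallel copies of its torus. Since bundles over $\Delta$ are trivial, the hole becomes $E'\times\Delta$, where $E'$ has genus $k$ and one boundary circle. The new plane field is a connection on $E'\times\Delta$ with the same boundary holonomy.

This holonomy now extends to a representation of $\pi_1(E')$. As $\Diff_c(\Int\Delta)$ is contractible, the associated flat bundle can be realized by a flat connection on $E'\times\Delta$ that agrees with the given one near the boundary. Connections form an affine space, so the two are homotopic relative to the boundary. Do this for every hole. Lemmas \ref{lemma-akbulut} and \ref{lemma-even} then give the first assertion.

Let $W'$ be the complement of the holes and of the surgery tubes $D^2\times T$. A leaf of $W\setminus\bigcup H_\alpha$ meets the tubes in disjoint disks. By $(*)$, the leaves of $W'$ are therefore dense in $W'$. Every leaf of the surgered manifold meets $W'$, because the leaves in $E'\times\Delta$ and the punctured-torus fibers all reach the boundary. The closure of any leaf is thus saturated and contains $W'$, so it is everything.
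\end{proof}

It remains to produce a plane field to which this proposition applies.

\subsection{Preparing the foliation}

\begin{piece}\label{pc-model}
\emph{A supply of capped tori.} On $(\R/20\Z)\times\R\times\C$, with coordinates $(u,z,w)$, consider the foliation spanned by $\del_z$ and by the flow $(u,w)\mapsto(u+t,e^{-t}w)$. Where $w\neq0$, put $t=-\log|w|$ and $v=u-t$. This identifies $\{w\neq0\}$ with $\R^2\times\TT$, where $(t,z)$ are coordinates on the leaves and $\TT$ is a torus with coordinates $(v,\arg w)$. Set
\[
R=[-6,6]\times[-2,12]\times\TT,\qquad
\Gamma=\{u=0,\ -2\leq z\leq0,\ |w|\leq e^6\}.
\]
Each transverse torus $\{(t_0,z_0)\}\times\TT\subset R$ with $z_0\leq0$ has the cap $\{u=0,\ z=z_0,\ |w|\leq e^{-t_0}\}$, which lies in $\Gamma$.

Fix an open disk $\Delta_0\subset\{7<v<13\}\subset\TT$, and identify it with $\R^2$ by coordinates $(s,r)$. The part of $R$ over $\Delta_0$ misses $\Gamma$. We orient the leaves by $(t,z)$ and the transversals by $(s,r)$.
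\end{piece}

\begin{piece}\label{pc-disk}
\emph{One special transverse disk.} Fix an odd non-decreasing function $\kappa$ with $\kappa=1$ on $[\frac12,\infty)$. Fix also $b_0\geq0$, supported in $[-1,1]$, with $b_0\geq4$ on $[-\frac12,\frac12]$. Put
\[
f_0(s,\theta)=\theta-b_0(s)\kappa(\theta),\qquad \rho=\sqrt{s^2+\theta^2},
\]
and consider the disk
\[
\Sigma=\bigl\{(t,z,s,r)=(\theta,\ 16-\rho^2,\ s,\ f_0(s,\theta))\ :\ \rho\leq2\bigr\}.
\]
It meets $R$ exactly along its boundary, at $z=12$. It is transverse to the foliation except on the part $\Sigma'$ where $|s|\leq1$ and $|\theta|\leq\frac12$, and there $z>14$.

Let $\mu(z,r)$ be compactly supported in $\{z>13\}$ and equal to $1$ near $\Sigma'$. Deform the plane field linearly to
\[
\bigl\langle\,\del_t-\mu\,b_0(s)\kappa'(t)\,\del_r,\ \del_z\,\bigr\rangle .
\]
Near $\Sigma'$ this field has the first integrals $s$ and $r+b_0(s)\kappa(t)$, which restrict to the coordinates $s$ and $\theta$ on $\Sigma$. Near the rest of $\Sigma$ nothing has changed. So the new field is transverse to all of $\Sigma$, and it is integrable near the compact set
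\[
\K=R\cup\Gamma\cup\Sigma .
\]

Embed the whole model as a tubular neighborhood of a circle inside a ball $B^4\subset W$. The Grassmannian is simply connected, so we can homotope $\F_0$ inside $B^4$ to agree with our field near $\K$. Theorem \ref{thm-thurston} then gives a foliation $\F_1$ that agrees with the model near $\K$ and with $\F_0$ outside $B^4$. Some compact set still meets all leaves. Each leaf meets $\K$ in a locally finite family of disjoint rectangles, arcs and points.
\end{piece}

\begin{piece}\label{pc-dense}
\emph{Making the leaves dense.} There are finitely many disjoint flow boxes $P_i=E_i\times\Delta_i$ in $W\setminus\K$, and open squares $\Delta_i'$ with closure in $\Int\Delta_i$, such that $\bigcup E_i\times\Delta'_i$ meets every leaf of $\F_1$.

To see this, start as in \ref{pc-graph} with finitely many flow boxes in $W\setminus\K$ whose interiors meet all leaves. We replace them, one at a time, by disjoint transverse disks. Each plaque of the current box meets the disks already chosen in a finite set, so some small disk $\{x\}\times\Delta$ centered on that plaque misses them. By compactness, smaller concentric squares in finitely many such disks meet all the plaques. Perturb the points $x$ to be distinct. When all boxes have been treated, thicken the disks.

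In disjoint sub-boxes of each $P_i$, make four twists. Use diffeomorphisms that agree near $\Delta'_i$ with the translations by $(a,0)$, $(a\sqrt2,0)$, $(0,a)$ and $(0,a\sqrt2)$, for a small $a>0$. Any orbit of the group they generate that meets $\Delta'_i$ is dense in $\Delta'_i$. Call the resulting plane field $\xi$.

Each hole has the form $H=E\times\Delta$, and we take $\Delta\subset\Int\Delta_i$. Enclose it in a \emph{block} $F\times\Delta_i$, where $F\subset\Int E_i$ is a smooth closed disk with $E\subset\Int F$. Choose the blocks pairwise disjoint, and small enough to leave the middle lanes passable. Let
\[
U=W\setminus(\K\cup\text{blocks}).
\]
\end{piece}

\begin{lemma}\label{lemma-dense}
Every leaf of $\xi|_U$ is dense in $U$.
\end{lemma}

\begin{proof}
Generate an equivalence relation on the leaves of $\F_1$ by relating the leaves through $E_i\times\{y\}$ and $E_i\times\{\phi(y)\}$, whenever $\phi$ is one of the four diffeomorphisms of $P_i$. Let $Z$ be the closure of the union of an equivalence class, and let $O_i$ be the open $\F_1$--saturation of $E_i\times\Delta'_i$. If $Z$ meets $O_i$, then it contains $O_i$. The sets $O_i$ cover $W$, so $Z$ is open, and $Z=W$.

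Put $U_0=W\setminus(\K\cup\bigcup P_i)$. For each leaf $L$ of $\F_1$, the set $L\cap U_0$ is connected by $(*)$. For equivalent leaves, these sets are joined through the middle lanes, and so lie in a single leaf of $\xi|_U$. Every leaf of $\xi|_U$ meets $U_0$. Its closure in $U$ therefore contains $U_0$ and is saturated, so it is $U$.
\end{proof}

\subsection{Corridors}

Fix the following data in each block $F\times\Delta_i$, with hole $E\times\Delta$.

First choose an open annulus in $\Int\Delta_i$, with oriented coordinates $(s,r)\in\R/\Z\times\R$, such that $\Delta\subset\{0<r<1\}$. Put $A=\{|r|\leq3\}$.

Next choose a smooth disk $F_0\subset F\setminus E$ on the outer side of the twist, where $\xi$ is horizontal, such that $\del F_0\cap\del F$ is an arc. Parametrize $\del F_0$ by $t\in\R/\Z$, so that $t=0$ lies in $\Int F$ and so that $\del_t$ followed by the outward normal orients the leaves. Choose two disjoint open intervals $J^1<J^2$ in $(0,1)$ that lie on the common arc.

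We call $J^1\times\Int\Delta_i$ and $J^2\times\Int\Delta_i$ the \emph{departure walls} of the block. The \emph{arrival wall} is $(-6,6)\times\{-2\}\times\Delta_0\subset\del R$. Adding all the walls to $U$ gives a foliated manifold with boundary $\bar U$.

A \emph{corridor} over a closed disk $V\subset A$ is a flow box $J\times[0,1]\times V$ in $\bar U$ that meets the walls exactly in its two end faces. Its first face is the subset $J\times V$ of a departure wall. Its last face is embedded in the arrival wall by $(t,y)\mapsto(t+\text{const},\,-2,\,h(y))$, for some orientation-preserving embedding $h\colon V\to\Delta_0$.

Lemma \ref{lemma-dense} gives a corridor over any small $V$. We need many corridors that are disjoint, although paths in $2$--dimensional leaves tend to cross. To prevent crossings we make them all follow one flow.

\begin{lemma}\label{lemma-flow}
There is a vector field on $\bar U$, tangent to the leaves, with the following property. For each departure wall $J^e\times\Int\Delta_i$ and each $y\in A$, some trajectory runs from $J^e\times\{y\}$ through $U$ to the arrival wall, and is transverse to the walls at both ends.
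\end{lemma}

This is proved in Section \ref{sec-appendix}.

\begin{lemma}[Disjoint corridors]\label{lemma-corridor}
There is a $\delta_0>0$ with the following property. Take finitely many closed disks $V_k\subset A$ of diameter less than $\delta_0$, each assigned to a departure wall. Then there are pairwise disjoint corridors over the $V_k$, starting on the assigned walls. Moreover, their departure intervals $[t_k-5d,t_k+5d]$ have a common length and are pairwise disjoint, and so are their arrival intervals $[a_k-5d,a_k+5d]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma-flow} and compactness, there are finitely many products $I_j\times Y_j$ of an interval and a disk in the departure walls, all of whose trajectories arrive transversally, and such that in each wall the interiors of the $Y_j$ cover $A$. Shrink the $I_j$ to make them disjoint. The trajectories then sweep out disjoint flow boxes $I_j\times[0,1]\times Y_j$. The arrival map has the form $(t,y)\mapsto(\alpha_j(t,y),h_j(y))$ with $\del_t\alpha_j>0$. By starting with small $Y_j$, we may assume that $h_j$ is an embedding.

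Choose $\delta_0$ so that each $V_k$ must lie in some $Y_j$ of its wall, with the intervals $\alpha_j(I_j,y)$, $y\in V_k$, sharing a common open subinterval. Fix such a $j=j(k)$. Pick $a_k$ in the common subinterval, with all $a_k$ distinct. Then pick distinct $t_k\in\Int I_{j(k)}$ so that, among indices with the same $j$, the $t_k$ are in the same order as the $a_k$.

In the flow box $I_j\times[0,1]\times Y_j$, for $y\in V_k$ and $|x|\leq5d$, join $(t_k+x,0,y)$ by a straight segment to the point $(t',1,y)$ with $\alpha_j(t',y)=a_k+x$. For small $d$ these segments sweep out corridors. Two corridors in the same flow box are in the same order at both ends of every plaque they share, so they are disjoint.
\end{proof}

\subsection{Threading the holes}\label{sec-tori}

In each block we now build a torus that climbs through the hole and then spirals back down. It fails to be transverse on many small patches. We then repair all the patches at once, using the disk $\Sigma$.

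\begin{piece}\label{pc-helix}
\emph{A torus with small wrinkles.} Take a large integer $Q$, the same for all blocks. Put $\delta=3/Q$ and $r_j=2-j\delta$. Let $\beta_1,\dots,\beta_Q$ be a partition of unity on $\R/\Z$ by translates of one function, with $\beta_l$ supported in $\{|s-l/Q|<1/Q\}$. For $k=(j,e,l)$ with $0\leq j<Q$, $e\in\{1,2\}$ and $1\leq l\leq Q$, assign the rectangle
\[
V_k=\{\,|s-l/Q|\leq10/Q,\ \ |r-r_j|\leq2\delta\,\}
\]
to the wall $J^e$. For $Q$ large, Lemma \ref{lemma-corridor} applies to the rectangles of all blocks together. It gives us corridors and numbers $t_k$, $a_k$, $d$.

For $0\leq j<Q$ and $0\leq t\leq1$, define
\begin{gather*}
\sigma_j(s,t)=\sum_{e,l}\tfrac12\,\beta_l(s)\Bigl(1+\kappa\Bigl(\frac{t-t_{(j,e,l)}}{d}\Bigr)\Bigr),\\
f(s,j+t)=r_j+\tfrac12\delta t-\tfrac34\delta\,\sigma_j(s,t).
\end{gather*}
As $t$ grows, $\sigma_j$ rises from $0$ to $1$ across $J^1$, and from $1$ to $2$ across $J^2$. So $f$ is smooth on $\R/\Z\times[0,Q]$, with $f(s,0)=2$ and $f(s,Q)=-1$. Also $|\sigma_{j+1}-\sigma_j|\leq1$, and hence
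\begin{equation}\label{eq-descend}
f(s,t+1)\leq f(s,t)-\delta/4 .
\end{equation}

For $0\leq t\leq Q$, let $\gamma(t)$ be the point of $\del F_0$ with parameter $t$. Extend $\gamma$ and $f$ smoothly to $t\in\R/(Q+1)\Z$ as follows. On $[Q,Q+1]$, let $\gamma$ trace a simple loop in $\Int F$ that stays where $\xi$ is horizontal, meets $F_0$ only at $\gamma(0)$, and pauses for a while at a point $x\in\Int E$. Meanwhile let $f$ be independent of $s$ and rise from $-1$ to $2$ with $\del_tf>0$, running through $[0,1]$ during the pause.

By \eqref{eq-descend}, the torus
\[
T'=\bigl\{(\gamma(t),\ s,\ f(s,t))\bigr\}
\]
is embedded in the block. It meets the hole exactly in $\{x\}\times\Delta$. It also has a cap in the interior of the block. Indeed, take $t_*\in(Q,Q+1)$ with $\gamma'(t_*)\neq0$, and use the disk in $\{\gamma(t_*)\}\times\Delta_i$ bounded by the circle $t=t_*$.

The torus $T'$ is transverse to $\xi$ wherever $\del_tf>0$. This holds outside the disjoint \emph{patches}
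\[
|s-l/Q|\leq10/Q,\qquad |t-j-t_k|\leq5d ,
\]
each of which lies in the first face of its corridor. On the $k$--th patch, put $\theta=(t-j-t_k)/d$ and rescale $s$ affinely to $[-5,5]$. Subtract a suitable function of $s$ from $r$, and divide by $\delta d/2$. In these new coordinates $(s,r)$ on $V_k$, the patch is the graph
\begin{equation}\label{eq-patch}
r=\theta-b(s)\kappa(\theta),\qquad (s,\theta)\in[-5,5]^2 .
\end{equation}
Here $b\geq0$ is supported in $(-\frac12,\frac12)$, and it is the same function for all patches.
\end{piece}

\begin{piece}\label{pc-align}
\emph{Lining up the corridors.} Renumber the patches of all blocks as $k=1,\dots,q$, so that $a_1>\dots>a_q$. Let $\Sigma_k$ be the translate of $\Sigma$ by $k\eps$ in the $r$--direction. Choose $0<\eps<1$ so small that all the $\Sigma_k$ are transverse to $\xi$ and miss the blocks and the corridors. Then choose a function $0<\lambda(s)\leq1$, equal to $1$ for $|s|\geq\frac12$, such that
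\begin{equation}\label{eq-small}
\lambda b<\eps/2 .
\end{equation}

Define $h'_k\colon V_k\to\Delta_0$ by $h'_k(s,r)=(s,\ \lambda(s)r+k\eps)$. Let $h_k$ be the embedding with which the $k$--th corridor arrives. Both are orientation-preserving embeddings of a disk, so $h'_k=\phi_kh_k$ for some $\phi_k\in\Diff_c(\Delta_0)$.

In the slab $\{|t|<6,\ -2<z<0\}$ of $R$, make a twist by $\phi_k$ whose middle lane runs in the $z$--direction and contains the interval $|t-a_k|\leq5d$. These intervals are disjoint, so the twists can be made in disjoint boxes. We keep the name $\xi$ for the resulting plane field.

Prolong each corridor along the leaves, through its lane, up to $z=0$. After smoothing at the arrival wall, we have disjoint flow boxes
\[
c_k\colon[-5,5]\times[-1,0]\times V_k\to W .
\]
The departure face is at $z=-1$, and $c_k(\theta,z,y)=(a_k+d\theta,\ z,\ h'_k(y))$ near $z=0$.
\end{piece}

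\begin{piece}\label{pc-repair}
\emph{Repairing the patches.} We replace the $k$--th patch by a new disk, parametrized by the same square. Recall that $\rho=\sqrt{s^2+\theta^2}$.

For $\rho\geq4$, we push the patch along its corridor:
\[
(s,\theta)\longmapsto c_k\bigl(\theta,\ \zeta(\rho),\ (s,\ \theta-b(s)\kappa(\theta))\bigr).
\]
Here $\zeta=16-\rho^2$ near $\rho=4$, while $-1\leq\zeta<0$ for $\rho>4$, and $\zeta=-1$ for $\rho\geq\frac92$. So nothing changes near the boundary of the square.

For $\rho\leq4$, choose non-decreasing cut-off functions $\mu_1(\rho)$ and $\mu_2(\rho)$ that rise from $0$ to $1$ inside $(2,3)$ and inside $(3,4)$, respectively. Put
\[
f_1=\lambda(s)\bigl(\theta-b(s)\kappa(\theta)\bigr),\qquad f_2=(1-\mu_1)f_0+\mu_1f_1 ,
\]
and send $(s,\theta)$ to the point $(t,z,s,r)$ of the model given by
\begin{equation}\label{eq-new}
t=(1-\mu_2)\theta+\mu_2(a_k+d\theta),\qquad z=16-\rho^2,\qquad r=f_2(s,\theta)+k\eps .
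\end{equation}
The two formulas match near $\rho=4$. The part $2\leq\rho\leq4$ lies in $R\cap\{z\geq0\}$, where $\xi$ is horizontal. The part $\rho\leq2$ is $\Sigma_k$.
\end{piece}

\begin{lemma}\label{lemma-repair}
The new patches are transverse to $\xi$, embedded, and pairwise disjoint.
\end{lemma}

\begin{proof}
\emph{Transversality.} For $\rho\leq2$ this holds by the choice of $\eps$. For $\rho\geq2$ it suffices to check that $\del r/\del\theta>0$. In that region $b\kappa'=b_0\kappa'=0$, which settles the case $\rho\geq4$. For $2\leq\rho\leq4$ we get
\[
\del_\theta f_2=(1-\mu_1)+\mu_1\lambda+\frac{\mu_1'(\rho)}{\rho}\,\theta\,(f_1-f_0).
\]
So it is enough to show that $\theta(f_1-f_0)\geq0$ for $2\leq\rho\leq3$. Both $f_0$ and $f_1$ are odd in $\theta$, so assume $\theta\geq0$. If $|s|\geq\frac12$, then $f_1-f_0=b_0\kappa\geq0$. If $|s|\leq\frac12$, then $1<\theta\leq3$, and $f_0\leq-1<f_1$ by \eqref{eq-small}.

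\emph{Injectivity and disjointness.} The parts $\rho>4$ are graphs in disjoint corridors, and they miss the parts $\rho\leq4$. Suppose that \eqref{eq-new} gives the same point for $(s,\theta)$ in patch $k$ and $(s',\theta')$ in patch $k'$, with $k\leq k'$. Then $s'=s$, and the coordinate $z$ gives $\theta'=\pm\theta$. If $\theta'=\theta$, the coordinate $r$ gives $k=k'$.

If $\theta'=-\theta\neq0$, the coordinates $t$ and $r$ give
\[
2\theta(1-\mu_2+\mu_2d)+\mu_2(a_k-a_{k'})=0,\qquad 2f_2(s,\theta)=(k'-k)\eps .
\]
The first equation forces $\mu_2>0$, $k<k'$ and $\theta<0$. Then $\rho>3$, and so $f_2=f_1\leq\lambda b<\eps/2$. This contradicts the second equation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The plane field $\xi$ of \ref{pc-align} is homotopic to $\F_0$ with compact support. We check the hypotheses of Proposition \ref{prop-fill} for its two kinds of holes.

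A hole in a block is threaded by the torus $T$ obtained from $T'$ by repairing its patches. The new patches meet the blocks only where they coincide with the old ones. By Lemma \ref{lemma-repair}, the tori $T$ are therefore embedded, disjoint and transverse. They miss all other holes, and they keep their caps inside the blocks.

These tori are null-homotopic. Indeed, an old patch and its replacement have the same boundary, and both factor through the contractible space obtained by gluing the domain of $c_k$ to $\R\times[0,\infty)\times\Delta_0$. So $T$ is homotopic to $T'$, which lies in a block.

A hole in the slab is threaded by a torus $\{(t_0,z_0)\}\times\TT\subset B^4$ through its horizontal part. Choose a different height $z_0$ for each such hole. Then these tori and their caps from \ref{pc-model} are pairwise disjoint. They miss the tori $T$, which avoid $\Gamma$ and cross the slab only in the lanes.

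On $U$ the field $\xi$ has not changed since Lemma \ref{lemma-dense}, and every leaf in the complement of the holes meets $U$. The closure of such a leaf is saturated and contains $U$, so the leaf is dense in the complement of the holes.

Proposition \ref{prop-fill} now gives a foliation $\F$ with all leaves dense. The torus $\{(-6,6)\}\times\TT\subset B^4$, at $t=-6$ and $z=6$, misses all the holes, threading tori and caps. So it is still transverse to $\F$.
\end{proof}

\subsection{Calibrating}

The following argument is standard; compare \cite{Su1,HL}.

\begin{piece}\label{pc-thom}
Let $\F$ be completely taut on $W$, with transverse torus $T$, and let $p\in W$. The leaf through $p$ is dense, so it meets $T$. A leaf-preserving isotopy then moves $T$ to pass through $p$. Choose a tubular neighborhood $D^2\times T$ whose disks lie in leaves, and pull back a non-negative bump form from $D^2$. This gives a closed compactly supported $2$--form $\omega_p$ that is non-negative on all leaves and positive on them near $p$. Since $T$ is null-homologous, $\omega_p=d\eta_p$ with $\eta_p$ compactly supported.
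\end{piece}

\begin{proof}[Proof of Proposition \ref{prop-calibrate}]
Let $W$ be the complement of the singular points. A transverse invariant measure defines a closed current on $W$. This current vanishes on each $\omega_p$, so the measure vanishes near each $p$.

Choose countably many points $p_i$ such that the sets where $\omega_{p_i}$ is positive cover $W$. For rapidly decreasing $\eps_i>0$, the series $\sum\eps_i\eta_{p_i}$ converges in $C^\infty(M)$. Its differential is positive on the leaves.

If the singularities are holomorphic, start instead with an exact form that is the standard K\"ahler form near each of them. Adding large multiples of finitely many $\omega_p$ gives the required $\omega$. Make $T\F$ perpendicular to its $\omega$--orthogonal complement. On $T\F$ choose a metric with area form $\omega$, and on the complement choose one with area form at least $|\omega|$. Near the singular points the Euclidean metric qualifies, so the metric can be taken smooth on $M$. Then $\omega$ has comass one and calibrates the leaves.
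\end{proof}

\subsection{Singularities}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
By the achiral form of Theorem \ref{thm-scorpan} \cite[Theorem 4.15]{S}, there is a foliation $\F_0$ with the required Euler classes and singularities. Take a small round ball in the complex coordinates at each singular point.

No leaf is contained in such a ball. Otherwise $|z_1|^2+|z_2|^2$ would attain its maximum over the closure of that leaf at a regular point. The plaque through this point lies in the closure and is a holomorphic curve, which contradicts the maximum principle.

So the complement of the open balls meets every leaf. Apply Theorem \ref{thm-main} to the complement of the singular points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-free}]
By \cite[Proposition 4.8]{S}, on the complement of a point $p$ there is a plane field $\xi$ with Euler classes $\tau$ and $\nu$. Take a chart $\R^4$ centered at $p$. Extend the restriction of $\xi$ to the unit sphere to a dilation-invariant field on $\R^4\setminus\{0\}$. This field descends to
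\[
Y=(\R^4\setminus\{0\})\big/(x\sim x/2)\ \cong\ S^1\times S^3 .
\]

Let $S^1\times\R\times\R^2$ be a tubular neighborhood of a generator of $\pi_1(Y)$, and put $Z=S^1\times\{0\}\times D^2$. Homotope the field to be tangent to the cylinders $S^1\times\R\times\{y\}$ near $Z$, and make it integrable by Theorem \ref{thm-thurston}. Every leaf of $Y\setminus Z$ leaves a fixed small neighborhood of $Z$, so Theorem \ref{thm-main} applies to $Y\setminus Z$.

In the resulting foliation of $Y$, every leaf comes close to $Z$ and therefore contains a circle generating $\pi_1(Y)$. Hence every leaf of the lifted foliation of $\R^4\setminus\{0\}$ is invariant under $x\mapsto x/2$, and in particular is unbounded.

Homotope $\xi$ to agree with this lift near the punctured closed unit ball, and make it integrable elsewhere by Theorem \ref{thm-thurston}. Every leaf now meets the complement of the open ball. Apply Theorem \ref{thm-main} to $M\setminus\{p\}$.
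\end{proof}

\subsection{Closed leaves and transversals}

\begin{proof}[Proof of Theorem \ref{thm-leaf}]
A plane field is a pair of unit sections of $\Lambda^+$ and $\Lambda^-$. Over $S$, such sections are classified up to homotopy by the Euler numbers of their orthogonal complements, which up to sign are $(\tau\pm\nu)\cdot S$. So $\xi$ can be homotoped to be normal to $S$ in case (1), and tangent to $S$ in case (2).

In case (1), make $\xi$ tangent to the fibers of a tubular neighborhood of $S$. Apply Theorem \ref{thm-thurston}, and then apply Theorem \ref{thm-main} to $M\setminus S$.

In case (2), recall Milnor's theorem \cite{Mi}: for $g\geq1$, the normal bundle of $S$ has a flat linear connection exactly when $|S\cdot S|\leq g-1$. The normal bundle of a leaf is flat, and a calibrating form has positive integral over a closed leaf. This proves necessity.

Conversely, take a flat connection. Multiply its holonomy by a homomorphism $\pi_1(S)\to\R_{>0}$, so that some loop has expanding holonomy. Then all horizontal leaves other than $S$ are unbounded in the normal bundle. Use this foliation on a tubular neighborhood of $S$, extend it by Theorem \ref{thm-thurston}, and apply Theorem \ref{thm-main} to $M\setminus S$.

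Since $S\neq0$ in real homology, some closed $2$--form on $M$ restricts to an area form on $S$. It is positive on the leaves near $S$. Adding large multiples of finitely many forms $\omega_p$ from \ref{pc-thom} makes it positive on all leaves.
\end{proof}

\section{Appendix}\label{sec-appendix}

\begin{proof}[Proof of Lemma \ref{lemma-flow}]
The vector field will be the leafwise gradient of a subharmonic function.

Near each wall, use leaf coordinates $(t,z)$ in which the wall is a level of $z$. Let $z$ increase into $U$ at the departure walls, and out of $U$ at the arrival wall. Choose a metric on the leaves that is Euclidean in these coordinates. Gradient, divergence, length and area are all taken along the leaves.

Fix a departure wall and a point $y\in A$. By Lemma \ref{lemma-dense}, an embedded path in a leaf joins $J^e\times\{y\}$ to the arrival wall. Thicken it to a flow box $[-1,1]\times[0,1]\times Y$, with leaf coordinates $(x_1,x_2)$, whose ends lie in the two walls. Arrange that, near both ends, $x_1$ depends only on $t$ and $x_2$ only on $z$. Put
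\[
\Theta=\frac1{1-x_1^2},\qquad \varphi=\Lambda x_2-\Theta .
\]
With positive constants $C_1,C_2$ independent of $\Lambda\geq1$, we have
\[
|\nabla\varphi|^2\geq C_1(\Lambda^2+x_1^2\Theta^4),\qquad
|\Div\nabla\varphi|\leq C_2(\Lambda+\Theta^3).
\]
The function $C_1x_1^2\Theta^4-C_2\Theta^3$ is bounded below. So for large $\Lambda$,
\[
\Div\nabla e^\varphi=e^\varphi\bigl(|\nabla\varphi|^2+\Div\nabla\varphi\bigr)\geq e^\varphi .
\]
Multiply $e^\varphi$ by a non-negative bump function on $Y$ that is positive at $y$, and extend it by zero.

Adding finitely many such functions, we obtain a smooth compactly supported $\Phi\geq0$ on $\bar U$ such that:
\begin{itemize}
\item $\Div\nabla\Phi\geq\Phi$;
\item $\del_z\Phi>0$ at all points of the walls where $\Phi>0$;
\item $\Phi$ is positive somewhere on each $J^e\times\{y\}$ with $y\in A$.
\end{itemize}
We claim that $\nabla\Phi$ is the required field. Take a compact arc $I\subset J^e\times\{y\}$ on which $\Phi\geq a>0$, and suppose that no trajectory from $I$ reaches the arrival wall. These trajectories stay in the compact set $\{\Phi\geq a\}$. They cannot return to a departure wall, since the field points inward there. So they are defined for all positive times.

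Let $Z_j$ be the region of the leaf that they sweep out between times $j$ and $j+1$. The flow is injective and its divergence is at least $a$, so
\[
\operatorname{area}(Z_j)\geq e^{aj}\operatorname{area}(Z_0)>0 .
\]

On the other hand, the time integral of $|\nabla\Phi|^2$ along a trajectory is at most $\max\Phi$. By the Cauchy--Schwarz inequality, each point of $Z_j$ is joined to $I$ by a leafwise path in the support of $\Phi$ of length at most $\ell=\sqrt{(j+1)\max\Phi}$. Cover that support by finitely many foliation charts such that the plaques have bounded area and each plaque meets a bounded number of others. Paths of length $\ell$ are covered by chains of $O(\ell+1)$ plaques. Hence, for some constant $C_3$,
\[
\operatorname{area}(Z_j)\leq e^{C_3\sqrt{j+1}} .
\]
For large $j$ the two estimates contradict each other. So some trajectory from $I$ arrives, and it is transverse to both walls by the second property of $\Phi$.
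\end{proof}

\end{document}
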